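# Deterministic sparse Fourier transforms with almost linear dependence on the sparsity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Iwen's deterministic sparse Fourier transform and its successors need at least $k^2$ samples and operations to approximate $k$ Fourier coefficients of an arbitrary length-$N$ signal. We break this quadratic barrier for every $N$. Our algorithm is deterministic and nonadaptive, and needs no preprocessing. For superpolylogarithmic $k$, it achieves the $\ell_1/\ell_1$ guarantee with $k^{1+o(1)}$ samples and time. It achieves the $\ell_2/\ell_1$ guarantee with $k^{1+o(1)}$ samples and $k^{3/2+o(1)}$ time. We also obtain explicit sets of $k^{1+o(1)}$ rows of the Fourier matrix from which basis pursuit recovers every $k$-sparse vector.

## 1. Introduction

Write $e(t)=e^{2\pi \mathrm i t}$ and $\log=\log_2$. We have query access to

$$f(a)=\sum_{\omega=0}^{N-1}x_\omega\, e(\omega a/N),\qquad a\in\mathbb Z_N,$$

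and want a $k$-sparse approximation to $x\in\mathbb C^N$. Let $\sigma_k(x)_p$ be the $\ell_p$ distance from $x$ to the $k$-sparse vectors. An *$\ell_p/\ell_1$ guarantee* here means an $\ell_p$ error of at most $\sigma_k(x)_p+O(k^{1/p-1})\,\sigma_k(x)_1$ for every $x$.

### Previous results

Iwen [1] gave the first deterministic sublinear-time algorithm. Suppose the $s$-th largest coefficient is $O(s^{-\alpha})$, with $\alpha>1$. His algorithm finds $B$ terms whose squared error exceeds the optimum by $O(\zeta B^{1-2\alpha})$, using $\tilde O(B^{2\alpha/(\alpha-1)}\zeta^{-2/(\alpha-1)})$ samples and time.

The best deterministic results I know for arbitrary signals are the following.

- Iwen [2] obtained $\ell_2/\ell_1$ in time $O(k^2\log^4N)$, using samples off the grid.
- Merhi, Zhang, Iwen and Christlieb [3] used grid samples only, for every $N$. For fixed $c\ge1$, in time $O(k^2\log^{11/2}N/\log k)$, they obtain
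$$\|x-z\|_2\le\sigma_k(x)_2+33k^{-1/2}\sigma_k(x)_1+198\sqrt k\,\|f\|_\infty N^{-c}.\tag{1}$$
- Li and Nakos [4] obtained the stronger $\ell_\infty/\ell_1$ guarantee with $O(k^2\log^2N)$ samples and $O(k^2\log^3N)$ time. They assume that $N$ is a power of two and that the signal-to-noise ratio is polynomial, and they use $\mathrm{poly}(N)$ preprocessing. For that guarantee, quadratically many samples are necessary.
- For the Walsh–Hadamard transform, Cheraghchi and Indyk [5] obtained $\ell_1/\ell_1$ in time $k^{1+\lambda}(\log N)^{O(1/\lambda)}$. Their method uses $\mathbb F_2$-linear lossless condensers and, as noted in [4], does not extend to $\mathbb Z_N$.

Randomized algorithms with nearly linear dependence on $k$ are known [6]. Both [3] and [4] single out a subquadratic deterministic $\ell_2/\ell_1$ bound as a hard open problem, because of its apparent link to explicit partial Fourier matrices with the restricted isometry property (RIP). Even without Fourier structure, the recent explicit RIP construction of Kümmerle and Mixon [7] has $k^{3/2+o(1)}$ rows. Our proof does not use RIP.

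### New results

Arithmetic, comparisons and elementary functions on real numbers have unit cost, as do operations on $O(L)$-bit integers, with $L$ defined below. Sparse vectors are stored as lists. The constant $C$ and all unsubscripted implied constants are absolute.

**Theorem 1.** Let $1\le k\le N$, $p\in[1,2]$ and $\varepsilon,\delta\in(0,\frac12]$. Put

$$L=\log\frac{N}{\varepsilon\delta},\qquad E=L^{C}\,2^{C\sqrt{\log k\,\log L}}.$$

There is a deterministic algorithm that reads $f$ on a set $T\subseteq\mathbb Z_N$ independent of $f$ and, for every $x\in\mathbb C^N$, returns a $k$-sparse $z$ with

$$\|x-z\|_p\le\sigma_k(x)_p+\varepsilon k^{1/p-1}\sigma_k(x)_1+\delta\|x\|_1.\tag{2}$$

Its costs, including the construction of $T$, are

$$|T|\le E\,\frac{k}{\varepsilon^2},\qquad \text{time}\le E\left(\frac{k}{\varepsilon^{2}}+\frac{k^{2-1/p}}{\varepsilon}\right).$$

If each sample is perturbed by at most $\nu$, the bound (2) increases by at most $Ek^{1/p}\nu$. The algorithm need not know $\nu$.

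For every $\lambda\in(0,1]$ we have $E\le k^\lambda L^{O(1/\lambda)}$. Thus $E=k^{o(1)}$ when $k=L^{\omega(1)}$. In that range, with fixed $\varepsilon$ and $\delta=N^{-O(1)}$, the comparison is as follows.

| Guarantee over $\mathbb Z_N$ | Previous samples and time | New samples | New time |
|---|---|---|---|
| $\ell_1/\ell_1$ | $k^{2+o(1)}$ | $k^{1+o(1)}$ | $k^{1+o(1)}$ |
| $\ell_2/\ell_1$ | $k^{2+o(1)}$ | $k^{1+o(1)}$ | $k^{3/2+o(1)}$ |

Since $\|x\|_1\le\sqrt N\|f\|_\infty$, taking $p=2$ and $\delta=N^{-c-1/2}$ in (2) implies (1). So the improvement does not come from weakening that guarantee. The exponent $1$ is optimal, because any set of fewer than $k$ samples vanishes on some nonzero $k$-sparse $x$.

The next corollary improves both exponents in the main result of [1].

**Corollary 2.** Fix $\alpha>1$, and suppose the $s$-th largest $|x_\omega|$ is at most $s^{-\alpha}$ for all $s$. For $1\le B\le N$ and $\zeta\in(0,\frac12]$, one can deterministically find a $B$-sparse $z$ with

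$$\|x-z\|_2^2\le\sigma_B(x)_2^2+\zeta B^{1-2\alpha}$$

using $O_\alpha(EB\zeta^{-2/(2\alpha-1)})$ samples and $O_\alpha(EB^{3/2}\zeta^{-3/(2\alpha-1)})$ time. Here $E$ is evaluated at $k=O_\alpha(B\zeta^{-2/(2\alpha-1)})$ and $L=O_\alpha(\log(N/\zeta))$.

**Corollary 3.** For $1\le k\le N$, one can construct in time $O(Ek^{3/2})$ a set of $O(Ek)$ rows of the $N\times N$ Fourier matrix whose kernel satisfies $\|x\|_2\le\|x\|_1/\sqrt k$. Here $L=O(\log 2N)$. Minimizing the $\ell_1$ norm subject to these measurements recovers exactly every vector with fewer than $k/4$ nonzero entries.

For unrestricted measurements, the same decoder has only polylogarithmic overhead.

**Theorem 4.** If the Fourier samples are replaced by suitable explicit nonadaptive linear measurements of $x$, then Theorem 1 holds with $E=L^C$.

### Method and credit

The quadratic bound arises from asking most hash functions in a family to isolate each heavy frequency. We ask much less: for each set of frequencies, *some* function in the family must have a fairly large image on it. There are two main steps.

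1. Section 3 shows that this weak property suffices for fast, stable recovery. The decoder never identifies the good function. It uses disagreements between buckets to decide which estimates to trust.
2. Sections 4 and 5 construct such a family and implement it with Fourier samples. Each function reduces several binary prefixes of the frequency modulo one small prime.

Several tools are borrowed. Recovery inside a bucket follows the prime-residue schemes of Cormode–Muthukrishnan [8] and Iwen [1, 2], with standard phase tests as in [4, 6]. Two-level measurements at several scales appear in [9], and extractor-based buckets in [10]. Enumerating cut points comes from disperser constructions [11], and the fingerprints are those of Karp and Rabin [12]. We reconcile estimates by the vertex-cover argument of Bar-Yehuda and Even [13]. The outer iteration is standard (see [5]), as is Gaussian interpolation [3, 14].

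## 2. Two basic lemmas

Let $n\ge64$ and $\Omega=\mathbb Z\cap[-2^{n-1},2^{n-1})$. We repeatedly use the fact that a nonzero integer of absolute value below $2^n$ has fewer than $n$ prime divisors.

Let $H_\kappa u$ keep the $\kappa$ largest entries of $u$ in magnitude, with ties broken by index. Put

$$\|v\|_{p,K}=\max_{|S|\le K}\|v_S\|_p.$$

**Lemma 5.** For all vectors $y,u$,
$$\|y-H_\kappa u\|_p\le\sigma_\kappa(y)_p+2\|u-y\|_{p,2\kappa}.$$

*Proof.* Let $S$ and $S'$ index the $\kappa$ largest entries of $y$ and $u$ respectively, and let $U=S\cup S'$. Let $y'$ equal $u$ on $U$ and $y$ elsewhere. Then $\|y-y'\|_p\le\|u-y\|_{p,2\kappa}$. Since $\|u_{U\setminus S'}\|_p\le\|u_{U\setminus S}\|_p$,

$$\|y'-H_\kappa u\|_p\le\|y'_{S^c}\|_p\le\sigma_\kappa(y)_p+\|y-y'\|_p.$$

The triangle inequality finishes the proof. ∎

For $0<\eta\le1$, let $\mathcal P(\eta)$ be the set of the first $\lceil4n/\eta\rceil$ primes. For $v\in\mathbb C^\Omega$ define the array

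$$(I_\eta v)(q,a,d)=\sum_{\omega\equiv a\ (q)}v_\omega\, e(\omega/2^d),\qquad q\in\mathcal P(\eta),\ a\in\mathbb Z_q,\ 0\le d\le n.$$

**Lemma 6.** Given an array $A$ with $\|A-I_\eta v\|_\infty\le\nu$, one can compute, without knowing $\nu$, a vector $\tilde v$ with

$$\|\tilde v-v\|_\infty\le\eta\|v\|_1+2\nu.$$

The array size, the running time and the support size of $\tilde v$ are at most $\eta^{-2}(n\log(2/\eta))^{O(1)}$.

*Proof.* Let $P=|\mathcal P(\eta)|$ and $\rho=\eta\|v\|_1/2+\nu$. Let $J_q(\omega)$ be the sum of $|v_{\omega'}|$ over $\omega'\ne\omega$ with $\omega'\equiv\omega\pmod q$. Then

$$\sum_qJ_q(\omega)\le n\|v\|_1\le P\eta\|v\|_1/4.$$

So more than $P/2$ primes have $J_q(\omega)\le\eta\|v\|_1/2$. For each of them,

$$|A(q,\omega\bmod q,d)-v_\omega e(\omega/2^d)|\le\rho\qquad(0\le d\le n).\tag{3}$$

For each pair $(q,a)$, set $\xi_0=0$. For $d=1,\dots,n$, choose $\xi_d\in\{\xi_{d-1},\xi_{d-1}+2^{d-1}\}$ to minimize

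$$|A(q,a,d)-e(\xi_d/2^d)A(q,a,0)|.$$

The pair casts one vote for the element of $\Omega$ congruent to $\xi_n$ modulo $2^n$.

Suppose $|v_\omega|>2\rho$, that (3) holds for $q$, and that $a=\omega\bmod q$. Assume inductively that $\xi_{d-1}\equiv\omega\pmod{2^{d-1}}$. The choice with $\xi_d\equiv\omega\pmod{2^d}$ gives a value at most $2\rho$. The other choice gives at least $2|v_\omega|-2\rho>2\rho$. Hence every $\omega$ with $|v_\omega|>2\rho$ receives more than $P/2$ votes.

For each $\omega$ with more than $P/2$ votes, let $\tilde v_\omega$ be the median over $q$ of $A(q,\omega\bmod q,0)$, taken separately for real and imaginary parts. By (3), its error is at most $\sqrt2\rho$. Set all other entries to zero; their error is at most $2\rho$.

There are $V=\sum_q q=O(P^2\log P)$ votes. So we compute at most $2V/P$ medians, each of $P$ complex numbers. The cost bounds follow. ∎

## 3. Recovery from weak hash families

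Let $K=2\kappa\le2^n$ be a positive even integer, let $Q\ge2$ be an integer, and put $r=\lfloor\log_QK\rfloor$.

**Definition.** Let $\Lambda\ge\max(n,Q)$. A *$(K,Q,\Lambda)$-bucket system* consists of families $\mathcal H_0,\dots,\mathcal H_r$ of maps $h:\Omega\to B_h$, together with weights $w_{h,b}:\Omega\to[0,\infty)$ for $b\in B_h$, such that:

- **(B1)** $\sum_j|\mathcal H_j|\le\Lambda$, and $|B_h|\le\Lambda Q^j$ for $h\in\mathcal H_j$.
- **(B2)** For every $S\subseteq\Omega$ of size $Q^j$, some $h\in\mathcal H_j$ has $|h(S)|\ge Q^j/\Lambda$.
- **(B3)** For all $h,\omega$, we have $w_{h,h(\omega)}(\omega)\ge1/\Lambda$ and $\sum_bw_{h,b}(\omega)\le\Lambda$.
- **(B4)** In time $\Lambda^{O(1)}$ one can list the families and, given $h$ and $\omega$, compute $h(\omega)$ and all nonzero $w_{h,b}(\omega)$.

By (B2) every family is nonempty, so $r+1\le\Lambda$.

A *bucket* is a triple $\beta=(j,h,b)$ with $h\in\mathcal H_j$ and $b\in B_h$, and we write $w_\beta=w_{h,b}$. The *home buckets* of $\omega$ are those with $b=h(\omega)$. There are at most $\Lambda$ of them.

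Fix a bucket system, $p\in[1,2]$ and $\gamma\in[2^{-n},\frac14]$. For $\beta=(j,h,b)$ put

$$\eta_\beta=\eta_j=\gamma\Lambda^{-7}(Q^j/K)^{1-1/p}.$$

The linear *sketch* of $y\in\mathbb C^\Omega$ is

$$\Phi y=\big(I_{\eta_\beta}(w_\beta y)\big)_\beta,$$

where $w_\beta y$ is the pointwise product. Since $p\le2$ and $Q^j\le K$,

$$Q^j\eta_j^{-2}=\Lambda^{14}\gamma^{-2}K\,(Q^j/K)^{2/p-1}\le\Lambda^{14}K/\gamma^2.$$

Also $\log(2/\eta_j)=O(\Lambda)$. Hence the sketch has at most $\Lambda^{O(1)}K/\gamma^2$ entries. Similarly $Q^j/\eta_j\le\Lambda^7K/\gamma$, so (B1) gives

$$\sum_\beta\eta_\beta^{-1}\le\Lambda^9K/\gamma.\tag{4}$$

**Lemma 7.** There is a deterministic decoder $D$, running in time $\Lambda^{O(1)}K/\gamma^2$, such that $\|Y-\Phi y\|_\infty\le\nu$ implies

$$\|D(Y)-y\|_{p,K}\le K^{1/p-1}\big(\gamma\|y\|_1+2\Lambda^7K\nu\big).$$

*Proof.* **Step 1: local estimates.** Apply Lemma 6 in each bucket $\beta$ to obtain an approximation $\tilde v_\beta$ of $w_\beta y$. For each home bucket $\beta$ of $\omega$, put $u_\beta(\omega)=\tilde v_\beta(\omega)/w_\beta(\omega)$. By (B3),

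$$|u_\beta(\omega)-y_\omega|\le\eta_\beta m_\beta,\qquad\text{where } m_\beta=\Lambda\big(\|w_\beta y\|_1+2\nu/\eta_\beta\big).\tag{5}$$

The decoder does not know the numbers $m_\beta$. By (B1), (B3) and (4), their sum $m$ satisfies

$$m\le\Lambda^3\|y\|_1+2\Lambda^{10}K\nu/\gamma.\tag{6}$$

**Step 2: reconciling the estimates.** We compute numbers $\mu_\beta\ge0$ such that, for every $\omega$ and every two of its home buckets $\beta,\beta'$,

$$|u_\beta(\omega)-u_{\beta'}(\omega)|\le\eta_\beta\mu_\beta+\eta_{\beta'}\mu_{\beta'}.\tag{7}$$

Call $\omega$ a *candidate* if it lies in the support of some $\tilde v_\beta$. For any other $\omega$, all estimates are zero and (7) is automatic.

Start with $\mu=0$ and scan the candidates' constraints once. When a constraint is violated, raise $\mu_\beta$ and $\mu_{\beta'}$ by the same amount $t$, chosen to give equality. Since $\mu$ only increases, all constraints hold at the end.

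By (5), the numbers $m_\beta$ also satisfy (7). So just after a raise, at least one of $\mu_\beta\le m_\beta$ and $\mu_{\beta'}\le m_{\beta'}$ holds. The raise therefore increases $\sum_\beta\min(\mu_\beta,m_\beta)$ by at least $t$, while it increases $\sum_\beta\mu_\beta$ by $2t$. Consequently

$$\sum_\beta\mu_\beta\le2m.\tag{8}$$

The decoder outputs $u_\omega=u_{\beta^*}(\omega)$, where $\beta^*$ minimizes $\eta_\beta\mu_\beta$ over the home buckets of $\omega$. This vector is supported on the candidates. By (5) and (7), **every** home bucket $\beta$ of $\omega$ satisfies

$$|u_\omega-y_\omega|\le\eta_\beta(m_\beta+2\mu_\beta).\tag{9}$$

**Step 3: the sorted errors.** Let $\Delta_1\ge\Delta_2\ge\cdots$ be the values $|u_\omega-y_\omega|$ in decreasing order. Fix $j\le r$, let $S$ index the $Q^j$ largest errors, and take $h$ from (B2). For each $b\in h(S)$, inequality (9) gives $\Delta_{Q^j}\le\eta_j(m_\beta+2\mu_\beta)$ with $\beta=(j,h,b)$. Summing over these distinct buckets and using (8),

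$$\frac{Q^j}{\Lambda}\,\Delta_{Q^j}\le5\eta_jm,\qquad\text{that is,}\qquad \Delta_{Q^j}\le5\gamma\Lambda^{-6}m\,K^{1/p-1}Q^{-j/p}.$$

Since $K<Q^{r+1}$,

$$\|u-y\|_{p,K}^p\le\sum_{j=0}^rQ^{j+1}\Delta_{Q^j}^p\le(r+1)Q\,\big(5\gamma\Lambda^{-6}mK^{1/p-1}\big)^p.$$

Now $(r+1)Q\le\Lambda^2$ and $\Lambda\ge5$. Hence $\|u-y\|_{p,K}\le\gamma\Lambda^{-3}mK^{1/p-1}$, and (6) gives the claimed bound.

**Cost.** The time for Step 1 and the number of candidates are at most $\Lambda^{O(1)}K/\gamma^2$. Each candidate has at most $\Lambda^2$ constraints. Each constraint is handled in time $\Lambda^{O(1)}$, using (B4) and binary search in sorted lists. ∎

Iterating this decoder replaces $\|y\|_1$ by the norm of the tail.

**Proposition 8.** Given $Y$ with $\|Y-\Phi y\|_\infty\le\nu$, one can compute $u$ with

$$\|u-y\|_{p,K}\le2\gamma K^{1/p-1}\sigma_\kappa(y)_1+2^{-n}\|y\|_1+4\Lambda^7K^{1/p}\nu$$

in time $\Lambda^{O(1)}\big(K/\gamma^2+K^{2-1/p}/\gamma\big)$.

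*Proof.* Set $z^0=0$. For $t=0,\dots,n$ put

$$u^t=z^t+D(Y-\Phi z^t),\qquad z^{t+1}=H_\kappa u^t,$$

and output $u^n$. Let $\rho_t=\|y-z^t\|_1$ and $\theta=2\Lambda^7K\nu$. Lemma 7, applied to $y-z^t$, gives

$$\|u^t-y\|_{p,K}\le K^{1/p-1}(\gamma\rho_t+\theta).\tag{10}$$

By Hölder's inequality, $\|u^t-y\|_{1,K}\le\gamma\rho_t+\theta$. Lemma 5 in the $\ell_1$ norm then gives

$$\rho_{t+1}\le\sigma_\kappa(y)_1+\rho_t/2+2\theta.$$

Thus $\rho_n\le2\sigma_\kappa(y)_1+2^{-n}\|y\|_1+4\theta$. Substituting this into (10) proves the error bound.

Each of the at most $\kappa$ nonzero entries of $z^t$ affects $\Lambda^{O(1)}$ buckets. In each such bucket it affects $(n+1)\lceil4n/\eta_j\rceil$ entries. Since $1/\eta_j\le\Lambda^7K^{1-1/p}/\gamma$, subtracting $\Phi z^t$ from a copy of $Y$ costs $\Lambda^{O(1)}K^{2-1/p}/\gamma$. ∎

## 4. A bucket system from prefix fingerprints

Assume $n\le K\le2^n$, and take

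$$Q=2^{\lceil\sqrt{\log K\,\log n}\,\rceil}.$$

Then $r\le\sqrt{\log K/\log n}$, and therefore

$$n\le Q\le2^n,\qquad n^r\le Q,\qquad r+1\le n.\tag{11}$$

Let $[\omega]_c\in[0,2^c)$ be the residue of $\omega$ modulo $2^c$. For a prime $\ell$ and $\mathbf c=(c_1,\dots,c_j)\in\{0,\dots,n\}^j$, define

$$h_{\ell,\mathbf c}(\omega)=\big([\omega]_{c_1}\bmod\ell,\ \dots,\ [\omega]_{c_j}\bmod\ell\big)\in\mathbb Z_\ell^j.$$

Let $\mathcal H_j$ consist of these maps, for all $\mathbf c$ and all $\ell$ among the first $4n^2Q$ primes. For $j=0$ there is a single constant map. The family is small because all $j$ coordinates use the same prime.

**Lemma 9.** Let $j\le r$. For every $S\subseteq\Omega$ of size $Q^j$, some $h\in\mathcal H_j$ satisfies

$$|h(S)|\ge\frac{|S|}{2(n+1)^j}.$$

*Proof.* The case $j=0$ is trivial, so assume $j\ge1$. For $\omega\in S$, define its *$c$-class*

$$S_c(\omega)=\{\omega'\in S:\omega'\equiv\omega \bmod 2^c\}.$$

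Then $S_0(\omega)=S$ and $S_n(\omega)=\{\omega\}$. For $0\le i\le j$, let $c_i(\omega)$ be the least $c$ with $|S_c(\omega)|\le Q^{j-i}$. By the pigeonhole principle, these numbers take fixed values $0=c_0\le c_1\le\dots\le c_j$ on a set $S'\subseteq S$ of size at least $|S|/(n+1)^j$.

*Claim.* For $\omega\in S'$ and $1\le i\le j$, the set $S'\cap S_{c_{i-1}}(\omega)$ meets at most $2Q$ different $c_i$-classes.

If $c_i=c_{i-1}$, it meets one class. Otherwise, take any $\omega'$ in this set. By the minimality of $c_i(\omega')=c_i$, the class $S_{c_i-1}(\omega')$ has more than $Q^{j-i}$ elements. This class lies inside $S_{c_{i-1}}(\omega)$, which has at most $Q^{j-i+1}$ elements. So there are fewer than $Q$ such $(c_i-1)$-classes. Each splits into at most two $c_i$-classes, which proves the claim.

Call a prime *bad* for $\omega\in S'$ if it divides a nonzero difference $[\omega]_{c_i}-[\omega']_{c_i}$, for some $1\le i\le j$ and $\omega'\in S'\cap S_{c_{i-1}}(\omega)$. By the claim there are at most $2Qj$ such differences, each below $2^n$ in absolute value. So at most $2Qjn\le2n^2Q$ primes are bad for $\omega$. By averaging, one of our $4n^2Q$ primes, say $\ell$, is bad for at most half of $S'$.

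Suppose $\ell$ is not bad for $\omega\in S'$, and let $\omega'\in S'\setminus\{\omega\}$. Since $S_{c_j}(\omega)=\{\omega\}$, there is a least $i\ge1$ with $\omega'\notin S_{c_i}(\omega)$. Then $h_{\ell,\mathbf c}(\omega)$ and $h_{\ell,\mathbf c}(\omega')$ differ in coordinate $i$. Thus $h_{\ell,\mathbf c}$ is injective on at least half of $S'$. ∎

We now choose smooth weights, which will make the buckets accessible from few samples. Let $\varphi(t)=e^{-\pi t^2}$. This function is unimodal, with maximum $1$ and integral $1$, and $e^\pi<24$. Hence

$$\sum_{a\in\mathbb Z}\varphi(t+a)\le2\quad(t\in\mathbb R),\qquad \varphi(t)\ge\tfrac1{24}\quad(0\le t\le1).\tag{12}$$

For an integer $M\ge1$, put

$$V_M(\omega)=\{v\in\mathbb Z: v\equiv\omega\ (M),\ |v|\le nM\}.$$

This set has at most $2n+1$ elements. For $h=h_{\ell,\mathbf c}$ and $b\in\mathbb Z_\ell^j$, define

$$w_{h,b}(\omega)=\prod_{i=1}^j\ \sum_{\substack{v\in V_{2^{c_i}}(\omega)\\ v\equiv b_i\ (\ell)}}\varphi(v/2^{c_i}),\tag{13}$$

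where the empty product is $1$.

**Lemma 10.** These maps and weights form a $(K,Q,Q^7)$-bucket system.

*Proof.* We use (11) throughout.

(B1): There are at most $(r+1)\cdot4n^2Q\cdot(n+1)^r\le Q^7$ maps. For $s\ge3$, the $s$-th prime is at most $2s\ln s$. So $\ell\le16n^3Q\le n^4Q$, and $|B_h|=\ell^j\le Q^{j+4}$.

(B2): Apply Lemma 9, noting that $2(n+1)^r\le Q^3$.

(B3): For $b=h(\omega)$, the $i$-th sum in (13) contains the term $v=[\omega]_{c_i}$. By (12), $w_{h,h(\omega)}(\omega)\ge24^{-j}\ge1/Q$. Also by (12), $\sum_bw_{h,b}(\omega)\le2^j\le Q$.

(B4): The primes are found by a sieve. The nonzero weights are found by enumerating at most $(2n+1)^j\le Q^2$ tuples $(v_1,\dots,v_j)$. ∎

## 5. Proof of Theorem 1

We need one interpolation estimate. Put $\tau=2^{-n^2}$. For integers $M\ge1$ and $\omega$, and real $t$, define

$$F_M(\omega,t)=\sum_{v\in V_M(\omega)}\varphi(v/M)\,e(vt),\qquad G_M(\omega,t)=\sum_{\substack{a\in\mathbb Z\\|a-Mt|\le n}}\varphi(a-Mt)\,e(\omega a/M).$$

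**Lemma 11.** We have $|F_M|\le 2$, $|G_M|\le2$ and $|F_M-G_M|\le\tau$.

*Proof.* The first two bounds follow from (12). The function $s\mapsto\varphi(s)e(Mts)$ has Fourier transform $a\mapsto\varphi(a-Mt)$. Poisson summation over $\omega/M+\mathbb Z$ therefore shows that the two sums are equal when their truncations are removed. Each truncation changes its sum by at most $2\sum_{a\ge0}\varphi(n+a)\le4\varphi(n)$. Finally, $8\varphi(n)\le\tau$. ∎

**Parameters.** Take

$$n=2\lceil L\rceil+64,\qquad\kappa=(2n+1)k,\qquad K=2\kappa,\qquad\gamma=\varepsilon/200.$$

Then $n\le K\le2^n$, $nN<2^{n-1}$ and $\gamma\ge2^{-n}$. Use the bucket system of Section 4, with $\Lambda=Q^7$. Since

$$\log Q\le\sqrt{\log k\,\log n}+O(\log n)\qquad\text{and}\qquad\log n=O(\log L),$$

each factor $Q^{O(1)}$ below is at most $E$ when $C$ is large enough.

**Step 1: lift the spectrum to the integers.** Define $y\in\mathbb C^\Omega$ by

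$$y_v=x_{v\bmod N}\,\varphi(v/N)\quad\text{for }|v|\le nN,$$

and $y_v=0$ otherwise. Each coefficient of $x$ has at most $2n+1$ lifts, whose weights sum to at most $2$. Hence

$$\|y\|_1\le2\|x\|_1,\qquad\sigma_\kappa(y)_1\le2\sigma_k(x)_1.\tag{14}$$

Let $g(t)=\sum_vy_ve(vt)=\sum_{\omega=0}^{N-1} x_\omega F_N(\omega,t)$. Let $\tilde f$ denote the observed samples, so that $|\tilde f-f|\le\nu$. Put

$$\tilde g(t)=\sum_{|a-Nt|\le n}\varphi(a-Nt)\,\tilde f(a\bmod N).$$

This uses at most $2n+1$ samples. With exact samples it equals $\sum_\omega x_\omega G_N(\omega,t)$. So Lemma 11 and (12) give, for every real $t$,

$$|\tilde g(t)-g(t)|\le\tau\|x\|_1+2\nu.\tag{15}$$

**Step 2: compute the sketch.** Fix $h=h_{\ell,\mathbf c}\in\mathcal H_j$, a prime $q\in\mathcal P(\eta_j)$, and $0\le d\le n$. The corresponding block of $\Phi y$ is

$$X(b,a)=\sum_{\omega\equiv a\ (q)}y_\omega\,w_{h,b}(\omega)\,e(\omega/2^d),\qquad(b,a)\in\mathbb Z_\ell^j\times\mathbb Z_q.$$

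For $(b',a')$ in the same group, put $t_0=a'/q+2^{-d}$. By (13), the Fourier transform of the block is

$$\widehat X(b',a'):=\sum_{b,a}X(b,a)\,e\!\left(\frac{b\cdot b'}{\ell}+\frac{aa'}q\right)=\sum_{\omega\in\Omega} y_\omega\, e(\omega t_0)\prod_{i=1}^jF_{2^{c_i}}(\omega,b_i'/\ell).$$

Replace each $F$ by $G$. By Lemma 11 and (14), this changes the value by at most $j2^j\tau\|x\|_1$. Expanding the product, the new value is

$$\sum_{a_1,\dots,a_j}\ \prod_{i=1}^j\varphi\!\left(a_i-\frac{2^{c_i}b_i'}{\ell}\right)\,g\!\left(t_0+\sum_{i=1}^j\frac{a_i}{2^{c_i}}\right),\tag{16}$$

where $a_i$ ranges over the integers with $|a_i-2^{c_i}b_i'/\ell|\le n$.

The coefficients in (16) are nonnegative and sum to at most $2^j$. We evaluate (16) with $\tilde g$ in place of $g$. By (15), the total error in $\widehat X(b',a')$ is at most

$$(j+1)2^j\tau\|x\|_1+2^{j+1}\nu\ \le\ \nu':=Q\big(\tau\|x\|_1+2\nu\big).$$

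Now apply the inverse Fourier transform on $\mathbb Z_\ell^j\times\mathbb Z_q$. Each output is an average of the inputs with unimodular coefficients, so its error is still at most $\nu'$. Doing this for every block gives an array $Y$ with $\|Y-\Phi y\|_\infty\le\nu'$.

Each value (16) uses at most $(2n+1)^{j+1}\le Q^4$ samples, at explicit positions independent of $f$. The inverse transforms cost a logarithmic factor per entry, by Bluestein's algorithm [15] along each axis. Thus listing the sample positions and computing $Y$ take $Q^{O(1)}k/\varepsilon^2$ samples and operations.

**Step 3: decode.** Apply Proposition 8 to $Y$ to obtain $u$. This takes time

$$Q^{O(1)}\big(k/\varepsilon^2+k^{2-1/p}/\varepsilon\big).$$

Define the sparse vector $\tilde x_\omega=u_\omega/\varphi(\omega/N)$ for $0\le\omega<N$, and output $z=H_k\tilde x$. By (12), $\|\tilde x-x\|_{p,2k}\le24\|u-y\|_{p,K}$. Lemma 5, Proposition 8 and (14) now give

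$$\|x-z\|_p\le\sigma_k(x)_p+192\gamma k^{1/p-1}\sigma_k(x)_1+96\cdot2^{-n}\|x\|_1+192\,Q^{50}K^{1/p}\big(\tau\|x\|_1+2\nu\big).$$

Here $192\gamma\le\varepsilon$. Since $Q,K\le2^n$ and $n\ge64$, the total coefficient of $\|x\|_1$ is at most

$$96\cdot2^{-n}+192\cdot2^{51n-n^2}\le2^{7-n}\le\delta.$$

The coefficient of $\nu$ is at most $Q^{O(1)}k^{1/p}$. This proves Theorem 1. ∎

## 6. Proofs of the other results

**Proof of Corollary 2.** For every $s$, the hypothesis gives

$$\sigma_s(x)_2=O_\alpha(s^{1/2-\alpha}),\qquad\sigma_s(x)_1=O_\alpha(s^{1-\alpha}),\qquad\|x\|_1=O_\alpha(1).$$

Apply Theorem 1 with $p=2$, $\varepsilon=\frac12$,

$$k=\min\big(N,\lceil A B\zeta^{-2/(2\alpha-1)}\rceil\big),\qquad\delta=\zeta N^{-\alpha}/A.$$

If $k=N$, both tail terms vanish. In either case, for any $c>0$ and sufficiently large $A=A(\alpha,c)$, the output $z'$ satisfies $\|x-z'\|_2\le c\zeta B^{1/2-\alpha}$. By Lemma 5, the vector $z=H_Bz'$ satisfies

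$$\|x-z\|_2\le\sigma_B(x)_2+2c\zeta B^{1/2-\alpha}.$$

Square this inequality and take $c$ small in terms of $\alpha$. ∎

**Proof of Corollary 3.** Take the set $T$ from Theorem 1 with $p=2$, $\varepsilon=\frac14$ and $\delta=1/(4N)$. By (2), the algorithm returns $0$ on the zero signal. It therefore returns $0$ for every $x$ in the kernel.

Let $a=\|H_kx\|_1$. Then $\sigma_k(x)_2^2\le(a/k)(\|x\|_1-a)\le\|x\|_1^2/(4k)$. So for $x$ in the kernel, (2) gives

$$\|x\|_2\le\left(\tfrac12+\tfrac14+\tfrac14\right)\|x\|_1/\sqrt k.$$

If also $x\neq0$ and $|S|<k/4$, then Cauchy–Schwarz gives $\|x_S\|_1<\|x\|_1/2$. Hence every $v$ supported on $S$ satisfies

$$\|v+x\|_1\ge\|v\|_1-\|x_S\|_1+\|x_{S^c}\|_1>\|v\|_1.$$

So $v$ is the unique $\ell_1$ minimizer consistent with its measurements. ∎

**Proof of Theorem 4.** We use the following consequence of the disperser theorem of Ta-Shma, Umans and Zuckerman [16, Theorem 1.4]. There is an absolute constant $c$ such that, for $0\le j\le n$, there is a map

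$$\Gamma_j:\{0,1\}^n\times[R_j]\to[W_j],\qquad R_j\le n^c,\quad W_j\ge2^j/n^c,$$

uniformly computable in time $n^{O(1)}$, with $|\Gamma_j(S\times[R_j])|\ge W_j/2$ whenever $|S|\ge2^j$. The same disperser was recently used in [17] for exact recovery of sparse binary vectors.

Take $n$ as in Section 5, and identify $\Omega$ with $\{0,1\}^n$. Put $\kappa=k$, $K=2k$ and $Q=2$. Let $\mathcal H_j=\{\Gamma_j(\cdot,s):s\in[R_j]\}$, and let $w_{h,b}$ be the indicator of $h^{-1}(b)$.

The disperser property forces $W_j\le2^{j+1}R_j$. For $|S|=2^j$, it also gives some $h\in\mathcal H_j$ with $|h(S)|\ge W_j/(2R_j)\ge 2^j/(2n^{2c})$. So this is a $(K,2,n^{O(1)})$-bucket system.

Extend $x$ by zero to $\Omega$, and measure $\Phi x$ with $\gamma=\varepsilon/4$. Apply Proposition 8, restrict its output to $[0,N)$, and keep the $k$ largest entries. Lemma 5 gives (2) and the noise bound, with all overheads $n^{O(1)}=L^{O(1)}$. ∎

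## 7. What remains open

The overhead $E$ for Fourier samples is not polylogarithmic, and we have not optimized its constants. Theorem 1 improves on the quadratic algorithms once $k$ exceeds a fixed power of $L$. As in [3], the error has an additive term that can be made an arbitrarily small inverse power of $N$.

For $p=2$, the only step that takes more than $Ek/\varepsilon^2$ time is subtracting the current approximation from the sketch. Whether the $\ell_2/\ell_1$ guarantee can be achieved deterministically in almost linear time remains open.
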